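# On the Approximability of Two-Dimensional Bin Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Two-Dimensional Bin Packing problem (2BP), a set of rectangles must be placed in as few unit squares as possible. The best known asymptotic approximation ratio is $1+\ln\frac32+\varepsilon\approx1.406$ [Bansal, Khan, SODA 2014]. It rests on rounding the rectangles to constantly many sizes at the loss of a factor $3/2$, and it has been open whether any rounding loses less.

We show that a loss of $55/38+\varepsilon$ suffices. This yields a deterministic polynomial-time asymptotic $1.37$-approximation for 2BP, with or without rotations. It also improves the asymptotic ratio for Three-Dimensional Strip Packing from $3/2+\varepsilon$ to $55/38+\varepsilon$.

## 1 Introduction

An instance of the Two-Dimensional Bin Packing problem (2BP) consists of $n$ rectangular *items*. Item $i$ has a width $w(i)\in(0,1]$, a height $h(i)\in(0,1]$, and area $a(i)=w(i)h(i)$. A solution places all items, axis-parallel and with disjoint interiors, in unit squares called *bins*. The objective is to minimize the number of bins. In the variant *with rotations*, items may be turned by 90 degrees. One can think of the bins as sheets of material from which the items are cut.

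In Three-Dimensional Strip Packing (3SP), each item also has a third side $z(i)\in(0,1]$. The items must be packed without rotations in $[0,1]^2\times[0,Z]$ for the smallest possible $Z$. In both problems we write $\mathsf{OPT}$ for the optimal value.

Unless $\mathsf{P=NP}$, 2BP has no asymptotic PTAS [4]. Its asymptotic approximation ratio was lowered from $2.125$ [10] to $2+\varepsilon$ [16], $1.692$ [7], $1.526$ [3], $1.5+\varepsilon$ [13], and finally $1+\ln\frac32+\varepsilon$ [5]. For 3SP the ratio is $3/2+\varepsilon$ [14]. To our knowledge, neither bound has been improved since 2014.

Both bounds come from a theorem of Jansen and Prädel [13], which rounds the items to constantly many types while increasing the optimum by a factor of about $3/2$. Bansal and Khan [5] showed that $3/2$ is optimal for *input-agnostic* roundings, which choose the rounded values independently of the instance. For arbitrary roundings they proved a lower bound of only $4/3$. This left open whether $3/2$, and with it $1+\ln\frac32$, can be beaten (see also the survey [9]). We answer both questions affirmatively.

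### 1.1 Our Results and Techniques

Throughout, let $\rho:=55/38<1.448$. Note that $1+\ln\rho<1.37$.

**Theorem 1.** *For every $\varepsilon>0$ there is a deterministic polynomial-time algorithm for 2BP, with or without rotations, that uses at most $(1+\ln\rho+\varepsilon)\mathsf{OPT}+O_\varepsilon(1)$ bins.*

**Theorem 2.** *For every $\varepsilon>0$ there is a deterministic polynomial-time algorithm for 3SP that achieves $Z\le(\rho+\varepsilon)\mathsf{OPT}+O_\varepsilon(1)$.*

Both follow from a new rounding theorem. A *fractional packing* is a finite family of packed bins with nonnegative weights, and its *value* is the total weight. Each rectangle inherits the weight of its bin. A fractional packing $Q$ *dominates* $P$ if the weight of every rectangle of $P$ can be distributed among rectangles of $Q$ that are at least as wide and at least as high, so that no rectangle of $Q$ receives more than its own weight. Domination is transitive.

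**Theorem 3.** *Let $\varepsilon,\sigma>0$. Every fractional packing of value $m$ in which all sides have length at least $\sigma$ is dominated by a fractional packing of value at most $(\rho+O(\varepsilon))m$ whose rectangles have only $O_{\varepsilon,\sigma}(1)$ different sizes.*

We do not determine the best constant in Theorem 3. Whether it equals $4/3$ remains open.

Our starting point is an idea of Armbruster, Grandoni, Husić, Tinguely and Wiese [1] for unsplittable flow with time windows. They use linear grouping [12] to replace some tasks by rounded *placeholders*. One subproblem works with the placeholders while the other keeps the exact lengths. They repeat this at every level of a recursion, and real tasks take the reserved places afterwards.

We use the same mechanism inside a bin. Linear grouping can round one side of a rectangle once the other side takes only constantly many values. Suppose that everything to the left and right of a rectangle $R$ is already a placeholder. Then $R$ can be widened until its width is $1$ minus a sum of placeholder widths. This leaves constantly many possible widths, so $R$ can become a placeholder too, while the other rectangles keep their exact sizes. In this way rounding spreads through a bin, even where there is no free space. We call a bin *peelable* if the process reaches all its rectangles. The resulting rounding depends on the input, so the lower bound of $3/2$ does not apply.

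The obstacles to peeling are *rows* and *columns*: sequences of rectangles that run from wall to wall with almost no gap. Rows of two rectangles are the most expensive to break. We prove that they need not be broken, after exchanging the axes if necessary. The only exception is a pinwheel, which costs just $4/3$. We break the longer rows by a random cut, and we recover the removed rectangles with harmonic shelves, as in [7], taken along a random vertical line.

### 1.2 Related work

The explicit hardness bound for 2BP without rotations is $1+1/2196$ [8]. Asymptotic approximation schemes are known when the bins may be slightly enlarged [4], when every item has a short side [17], and for guillotine packings [6]. The last of these also applies linear grouping repeatedly, along the cutting stages.

Our step from $\rho$ to $1+\ln\rho$ is the Round-and-Approx method of Bansal, Caprara and Sviridenko [3], in the form used in [5]. We include its proof. For recent progress on the related knapsack problem, see [15].

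## 2 A 1.37-approximation for 2BP

In this section we derive Theorems 1 and 2 from Theorem 3. We assume that $1/\varepsilon$ is an integer and at least $10$. Constants hidden in $O(\varepsilon)$ are absolute. For 2BP we set $z(i)=1$ for all $i$.

We use two known results. Part (a) of the first follows by packing the shelves of Next-Fit-Decreasing-Height into bins with Next-Fit.

**Lemma 4** ([11]). *In polynomial time one can pack*

*(a) items of total area $a$ into at most $4a+3$ bins;*

*(b) items of width at most $\varepsilon W$, height at most $\varepsilon H$ and total area at most $(1-2\varepsilon)WH$ into a $W\times H$ rectangle.*

**Theorem 5** ([2]). *For 2BP with or without rotations and fixed $\varepsilon>0$, one can compute in polynomial time a fractional packing of value at most $(1+\varepsilon)\mathsf{OPT}+O_\varepsilon(1)$ in which the bins containing any given item have total weight at least $1$.*

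We first gather thin and small items into blocks, so that Theorem 3 applies. The next lemma is a variant of structural results in [2, 17], and we prove it in Appendix A. Horizontal items may be *sliced* by horizontal cuts, and vertical items by vertical cuts.

**Lemma 6.** *For every $\delta>0$ there is a computable $K=K(\varepsilon,\delta)$ with the following property. Consider a packed bin in which each item is labelled large, horizontal, vertical or small. Suppose that large and horizontal items are wider than $\delta$, and that large and vertical items are higher than $\delta$. After discarding slices of total area at most $4\varepsilon$, there is a packing of at most $K$ rectangular blocks in one bin such that:*

- *each large item is a block of its own;*
- *the horizontal slices lie on top of each other in horizontal blocks;*
- *the vertical slices stand side by side in vertical blocks;*
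- *the other blocks are empty, and their total area is at least that of the small items.*

Given $\delta$, let $\sigma=\min\{\delta,\varepsilon/K\}$ and $\delta'=\varepsilon\sigma/2$. An item is

- *large* if both sides exceed $\delta$;
- *horizontal* if $w(i)>\delta$ and $h(i)\le\delta'$;
- *vertical* if $h(i)>\delta$ and $w(i)\le\delta'$;
- *small* if both sides are at most $\delta'$;
- *medium* otherwise.

The algorithm tries the $1/\varepsilon$ values of $\delta$ obtained by starting from $\varepsilon$ and iterating $\delta\mapsto\delta'$.

### 2.1 Assigning items to boxes

A *box* $B$ has a width $W\ge\sigma/2$, a height $H\ge\sigma/2$, and one of four kinds. The kind determines which items $B$ admits and their *load* $\ell_B(i)$.

| Kind | Admitted items | Load |
|---|---|---|
| single | large, with $w(i)\le W$ and $h(i)\le H$ | $1$ |
| horizontal | horizontal, with $w(i)\le W$ | $h(i)/H$ |
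| vertical | vertical, with $h(i)\le H$ | $w(i)/W$ |
| area | small | $a(i)/(WH)$ |

With rotations, an item is admitted if one of its two orientations is. In all cases $\ell_B(i)\le4a(i)/\sigma^2$.

We guess a set $\mathcal B$ of $O_\varepsilon(1)$ boxes. Each of their sides equals a side of an item or is a multiple of $\varepsilon\sigma$ in $(0,1]$. A *configuration* $C$ is a multiset of boxes that fits in one bin, and $n_B(C)$ is the multiplicity of $B$ in $C$. Consider the linear program

$$
\begin{aligned}
\min\ &\sum_Cx_C+11\sum_iz(i)a(i)d_i\\
\text{s.t. }\ &d_i+\sum_By_{iB}=1&&\text{for every item }i,\\
&\sum_iz(i)\ell_B(i)y_{iB}\le\sum_Cn_B(C)x_C&&\text{for every }B\in\mathcal B,\\
&x,y,d\ge0 .
\end{aligned}
$$

The variable $y_{iB}$ exists only if $B$ admits $i$, and $d_i$ is the fraction of $i$ that is *discarded*.

Let $\Lambda$ be the smallest optimal value over all guesses, and take a corresponding basic optimal solution. It has at most $n+|\mathcal B|$ positive variables, so it splits at most $|\mathcal B|$ items. We discard those items entirely. This gives a solution of value at most $\Lambda+O_\varepsilon(1)$ with integral $y$ and $d$.

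### 2.2 From boxes to a packing

**Lemma 7.** *A feasible solution of value $V$ with integral $y$ and $d$ can be turned into a 3SP packing of all items with $Z\le(1+O(\varepsilon))V+O_\varepsilon(1)$. If all $z(i)=1$, we obtain a packing into that many bins.*

*Proof.* Fix a box $B$ and let $L_B=\sum_iz(i)\ell_B(i)y_{iB}$. Sort its items by nonincreasing $z(i)$ and fill copies of $B$ in this order. Each copy is filled up to load $1$, or up to $1-2\varepsilon$ for an area box, where we use Lemma 4(b). Every copy except the last has load at least $1-3\varepsilon$.

Each copy becomes a layer whose thickness is the $z$-value of its first item. This is at most the $z$-value of every item in the previous layer. Hence the layers have total thickness at most $1+L_B/(1-3\varepsilon)$.

For each of the $O_\varepsilon(1)$ configurations $C$, open a slab of thickness $\lceil x_C/(1-3\varepsilon)\rceil+2$. It contains $n_B(C)$ shafts with cross-section $B$. Fill the shafts greedily with the layers. A shaft is closed only after it has received thickness at least $x_C/(1-3\varepsilon)+1$, so all layers fit.

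Finally, sort the discarded items by nonincreasing $z(i)$. Cut the list into groups of area in $[1,2)$, where the last group may be smaller. By Lemma 4(a) each group fits in $11$ full layers. As above, their total thickness is at most $11(1+\sum_iz(i)a(i)d_i)$.

If all $z(i)=1$, every layer starts at an integer coordinate, and the unit slabs are the bins. ∎

For 3SP the algorithm now applies Lemma 7. For 2BP it first packs some items as follows.

**Lemma 8.** *For 2BP we can pack some of the items into $(\ln\rho+O(\varepsilon))\mathsf{OPT}+O_\varepsilon(1)$ bins and find, for the remaining items, a feasible solution with integral $y$ and $d$ of value at most $\Lambda/\rho+\varepsilon\,\mathsf{OPT}+O_\varepsilon(1)$.*

*Proof.* Let $m\ge1$ be the value of the fractional packing from Theorem 5. Draw $t=\lceil m\ln\rho\rceil$ of its bins independently, with probabilities proportional to their weights. Each item remains uncovered with probability at most $(1-1/m)^t\le1/\rho$.

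Keep the assignment from Section 2.1. Let $X_B$ be the load of the uncovered items assigned to $B$, and let $X_0$ be the area of the uncovered discarded items. Changing one draw changes each of these variables by at most $4/\sigma^2$. By the Efron–Stein inequality, each has variance $O_\varepsilon(t)$. Thus

$$\Phi=\sum_{B\in\mathcal B\cup\{0\}}(X_B-\mathbb EX_B)^2$$

has expectation $O_\varepsilon(t)$.

The function $\Phi$ is quadratic in the indicators of the uncovered items, so its conditional expectations can be computed in polynomial time. We can therefore fix the draws one by one, deterministically, so that $\Phi=O_\varepsilon(t)$. Then each variable is at most $1/\rho$ times its value before sampling, plus $O_\varepsilon(\sqrt t)$.

Replace $x$ by $x/\rho$ and add weight $O_\varepsilon(\sqrt t)$ to each configuration that consists of a single box. This is feasible for the uncovered items. The claim follows from $O_\varepsilon(\sqrt t)\le\varepsilon\,\mathsf{OPT}+O_\varepsilon(1)$. ∎

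### 2.3 Running time

**Lemma 9.** *For fixed $\varepsilon$, both algorithms run in polynomial time.*

*Proof.* There are $n^{O_\varepsilon(1)}$ guesses for $\delta$ and $\mathcal B$. A configuration has at most $4/\sigma^2$ boxes, so each guess has $O_\varepsilon(1)$ candidate configurations. We test a candidate by trying all positions whose coordinates are sums of box sides. The linear programs and the constructions in Lemmas 7 and 8 take polynomial time. ∎

### 2.4 Approximation guarantee

**Lemma 10.** $\Lambda\le(\rho+O(\varepsilon))\mathsf{OPT}$.

*Proof.* There is a fractional packing of value $\mathsf{OPT}$ in which item $i$ has total weight $z(i)$. For 2BP, take an optimal solution. For 3SP, take the cross-sections of an optimal solution, weighted by their thickness. In particular, $\sum_iz(i)a(i)\le\mathsf{OPT}$.

An item is medium for at most two of the tried values of $\delta$. So for some $\delta$, the medium items contribute at most $2\varepsilon\,\mathsf{OPT}$ to this sum. Discard them and apply Lemma 6 to every bin. Distribute the small items fractionally, by area, among the empty blocks. Then discard every block with a side shorter than $\sigma$, together with its content. This loses area at most $K\sigma\le\varepsilon$ per bin. In total, the discarded weighted area is at most $7\varepsilon\,\mathsf{OPT}$.

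Apply Theorem 3 to the fractional packing of the remaining blocks, and delete the rectangles that receive no weight. For each resulting size, create one box of each kind. The content of a block has load at most $1$ in any box of the matching kind that is at least as large.

Let each rectangle choose a kind independently, in proportion to the weight it receives from blocks of that kind. This splits the bins into configurations and defines $x$. Following each item to its blocks, and from there to the boxes, defines $y$. We obtain a feasible solution of value at most $(\rho+O(\varepsilon))\mathsf{OPT}$.

It remains to give the boxes the form that we guess. Delete the boxes that admit no item. Shrink both sides of each single box, the width of each horizontal box and the height of each vertical box to the largest corresponding side of an admitted item. Round all other sides down to multiples of $\varepsilon\sigma$. All sides remain at least $\sigma/2$. Loads grow by a factor of at most $(1-\varepsilon)^{-2}$, and we scale $x$ by this factor. ∎

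### 2.5 Proof of Theorems 1 and 2

*Proof of Theorem 1.* Apply Lemma 8, and then Lemma 7 to the remaining items. By Lemma 10, the number of bins is at most $(\ln\rho+1+O(\varepsilon))\mathsf{OPT}+O_\varepsilon(1)$. The theorem follows from Lemma 9 after rescaling $\varepsilon$. ∎

*Proof of Theorem 2.* Combine Lemmas 7, 9 and 10, and rescale $\varepsilon$. ∎

## 3 Rounding with a loss of 55/38

We now prove Theorem 3. Section 3.1 reduces it to two lemmas. The first is proved in Section 3.2, and the second in Sections 3.3 and 3.4.

### 3.1 Preliminaries

All rectangles in this section have sides of length at least $\sigma$, so a bin holds at most $M=\lfloor1/\sigma^2\rfloor$ of them. Set

$$\eta=\varepsilon\sigma/2,\qquad\gamma=\eta/(2M+1).$$

Fix a multiple $N$ of $\lfloor1/\sigma\rfloor!$ with $N\ge M/\gamma$. A length is *standard* if it is a multiple of $1/N$.

Two rectangles *$x$-overlap* if their open projections on the $x$-axis intersect, and similarly for $y$. A *chain* is a sequence of rectangles in which each one $y$-overlaps the next and lies to its left.

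A bin is *peelable* if its rectangles can be ordered so that each of them satisfies at least one of the following conditions:

- **(P1)** its width or its height is standard;
- **(P2)** it $x$-overlaps all later rectangles;
- **(P3)** it $y$-overlaps all later rectangles.

**Lemma 11.** *A fractional packing of value $m$ that consists of peelable bins is dominated by one of value at most $(1+\varepsilon)m$ with $O_{\varepsilon,\sigma}(1)$ different sizes.*

**Lemma 12.** *Every bin of weight $1$ is dominated by a fractional packing of value at most $\rho+O(\varepsilon)$ that consists of peelable bins.*

*Proof of Theorem 3.* Apply Lemma 12 to each bin and scale the result by the weight of that bin. Then apply Lemma 11 to the union. ∎

### 3.2 Rounding peelable bins

*Proof of Lemma 11.* We proceed in rounds $r=1,\dots,M$. Before round $r$, the first $r-1$ rectangles of every bin have been replaced by placeholders. Over all bins, the placeholders have $O_{\varepsilon,\sigma}(1)$ sizes. All other rectangles have their original sizes and positions.

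*Fixing one side.* Let $R$ be the $r$-th rectangle of a bin, if it exists. If $R$ satisfies (P1), we do nothing.

Suppose that $R$ satisfies (P2). Consider the rectangles that precede $R$ in some chain. They do not $x$-overlap $R$, so they are placeholders. Push them as far left as possible. Only other members of this set can block them. In the same way, push to the right all rectangles that follow $R$ in some chain. Now widen $R$ until it is blocked on both sides. Its new width is $1$ minus a sum of at most $M$ placeholder widths. The case (P3) is symmetric.

After this step, one side of $R$ lies in a set of $O_{\varepsilon,\sigma}(1)$ values that is common to all bins.

*Fixing the other side.* Divide the $r$-th rectangles into classes according to which side is fixed and to its value. Sort each class by the other side in nonincreasing order. Cut it into $G=\lceil M/\varepsilon\rceil$ groups of equal weight, splitting a bin into copies where necessary.

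Within each group, shrink the other side of every rectangle to the minimum in that group. The shrunken rectangles are the new placeholders. The original rectangles of group $g+1$ send their weight to the placeholders of group $g$, which are at least as large. Those of the first group send their weight to new bins that hold a single $1\times1$ rectangle. These new bins take no part in later rounds.

A round adds $O_{\varepsilon,\sigma}(1)$ sizes and weight at most $m/G$. Later rounds move placeholders but never resize them. After $M$ rounds the lemma follows. ∎

### 3.3 Rows and columns

Fix a bin. Mark $0$, $1$ and the $x$-coordinates of all vertical sides. Join consecutive marks at distance at most $\gamma$ into *clusters*. The clusters span total length at most $\eta<\sigma/2$.

A chain is a *row* if

- the left side of its first rectangle lies in the cluster of $0$,
- the right side of its last rectangle lies in the cluster of $1$, and
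- the facing sides of any two consecutive rectangles lie in a common cluster.

A row has total width at least $1-\eta$. Every other chain has total width less than $1-\gamma$. A row is *short* if it has exactly two rectangles, and *long* if it has at least three. *Columns* are defined in the same way with the axes exchanged. Two rows or columns are *disjoint* if they share no rectangle.

**Lemma 13.** *Let $S$ be a set of rectangles of the bin that contains no long row and no two disjoint short rows. Then the bin formed by $S$ is dominated by one peelable bin. The same holds for columns.*

*Proof.* A rectangle that forms a row by itself $y$-overlaps no other rectangle, and we widen it to $1$. We widen every rectangle that belongs to no row within $S$ to the next standard length.

Every chain still has total width at most $1$. Indeed, short rows are unchanged, and a chain that is not a row grows by at most $M/N\le\gamma$. Keep all $y$-coordinates, and place the left side of each rectangle at the largest total width of a chain that can precede it. This is a feasible packing.

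The short rows form a bipartite graph with no two disjoint edges. So, if there are any, they share one rectangle $A$, and all partners of $A$ lie on the same side of it. The partners lie in a vertical strip of width at most $1-w(A)$, and each has width at least $\max\{\sigma,\,1-w(A)-\eta\}$. Since $\sigma>\eta$, any two of them $x$-overlap.

Order the widened rectangles first, then $A$, and then its partners. They satisfy (P1), (P3) and (P2), respectively. ∎

**Lemma 14.** *Suppose that the bin has two disjoint short rows and two disjoint short columns. Then there are four rectangles such that removing any one of them leaves a set to which Lemma 13 applies.*

*Proof.* Collapse every cluster, on both axes, to a point, keeping the walls at $0$ and $1$. The rectangles keep positive sides and disjoint interiors. Coordinates below refer to this picture, while "$x$-overlap" and "$y$-overlap" refer to the original one.

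*Step 1: each of the two rows shares a rectangle with each of the two columns.* Suppose that the row $(L,R)$ and the column $(B,T)$ share none. Let $L$ and $R$ meet at $x=a$, and let $B$ and $T$ meet at $y=b$.

The closed $y$-projections of $L$ and $R$ intersect. No other rectangle has a point of this intersection in the interior of its $y$-projection, since it would then intersect the interior of $L$ or $R$. Applied to $B$ and $T$, this shows that the intersection is $\{b\}$.

By reflection, assume that $L$ lies above $y=b$ and $R$ below. Then $B$ lies to the left of $x=a$ and $T$ to the right. Since $B$ and $T$ touch, all four rectangles have a corner at $(a,b)$, and together they cover a neighbourhood of this point.

The second row must contain $B$ or $T$. Otherwise, by the same argument, its rectangles would also have a corner at $(a,b)$. Likewise, the second column must contain $L$ or $R$.

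After a rotation by 180 degrees if necessary, the second row is $(B,R')$, so $B=[0,a]\times[0,b]$. We have $R'\ne R$. We also have $R'\ne T$, because $B$ and $T$ $x$-overlap and hence cannot $y$-overlap. Therefore $R'$ lies below $R$, and $R$ touches neither the bottom nor the top wall.

The second column is thus $(B',L)$ for some $B'\notin\{B,R\}$ with $y$-projection $[0,b]$. Any such rectangle intersects the interior of $B$ or $R$, a contradiction.

*Step 2: the bin is a pinwheel.* By Step 1, the two rows and the two columns consist of the same four rectangles. Each touches a vertical and a horizontal wall, so they occupy the four corners. Call them $A$ (bottom left), $B$ (bottom right), $C$ (top left) and $D$ (top right).

Since $A$ is below $C$ and $B$ is below $D$, the pairs $(A,D)$ and $(C,B)$ cannot both $y$-overlap. So the rows are $(A,B)$ and $(C,D)$. Similarly, the columns are $(A,C)$ and $(B,D)$. Hence

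$$
\begin{aligned}
C&=[0,x_2]\times[y_1,1],&D&=[x_2,1]\times[y_2,1],\\
A&=[0,x_1]\times[0,y_1],&B&=[x_1,1]\times[0,y_2].
\end{aligned}
$$

All other rectangles lie between $x_1$ and $x_2$ and between $y_1$ and $y_2$.

By symmetry it suffices to consider the removal of $A$. As $A$ and $D$ have disjoint interiors, we have $y_1\le y_2$ or $x_1\le x_2$.

If $y_1\le y_2$, every remaining column starts with $B$ and continues with a rectangle whose bottom is at $y_2$. That rectangle is $C$ or $D$. So all remaining columns are short and contain $B$. If $x_1\le x_2$, then in the same way all remaining rows are short and contain $C$. ∎

### 3.4 Covering an arbitrary bin

For an interval $I\subseteq[0,1]$, let $k(I)=\lfloor1/|I|\rfloor$. We need the following distribution, which is constructed in Appendix B.

**Lemma 15.** *There is a probability measure $\mu$ on $[0,1]$ with density at most $2$ such that*

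*(a) $k(I)\mu(I)\ge\frac{15}{32}$ for every interval $I$ of positive length;*

*(b) $\sum_{j=1}^r\big(k(I_j)\mu(I_j)-\frac{15}{32}\big)\ge\frac{23}{32}$ for every partition of $[0,1]$ into $r\ge3$ such intervals.*

*Proof of Lemma 12.* If Lemma 14 applies, give weight $1/3$ to each of the four peelable bins that it yields through Lemma 13. Every rectangle is represented in at least three of them, and the value is $4/3<\rho$.

Otherwise, after exchanging the axes if necessary, there are no two disjoint short rows. We define two random peelable bins, each with finitely many outcomes. Let $I_i$ be the $x$-projection of rectangle $i$, and set

$$E_i=k(I_i)\mu(I_i),\qquad b=\tfrac{15}{32},\qquad c=\tfrac{23}{32}-\varepsilon,\qquad\lambda_i=\frac{E_i-b}{c}.$$

By Lemma 15(a), $\lambda_i\ge0$.

*The shelf bin.* Draw $x$ from $\mu$. The rectangles whose open $x$-projection contains $x$ have disjoint open $y$-projections. Replace each such rectangle $i$ by a shelf of $k(I_i)$ rectangles of width $1/k(I_i)$ and height $h(i)$, and drop all other rectangles. All widths are standard, so this bin is peelable. In expectation it provides $E_i$ places for $i$.

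*The cut bin.* We claim that $\sum_i\lambda_i\ge1$ along every long row. Extend the projections of the row to a partition of $[0,1]$. This increases no value $k(I_i)$, and it adds total measure at most $2\eta$. Since $k(I_i)\le1/\sigma$, Lemma 15(b) gives

$$\sum_i(E_i-b)\ge\tfrac{23}{32}-2\eta/\sigma=c,$$

which proves the claim.

Build a directed graph on the rectangles that do not form a row by themselves. It has an arc $(i,j)$ whenever $(i,j)$ is a chain whose facing sides lie in a common cluster, unless $(i,j)$ is a short row. *Sources* are the rectangles whose left side lies in the cluster of $0$. *Sinks* are those whose right side lies in the cluster of $1$. The source–sink paths are exactly the long rows.

Let $\pi(i)$ be the minimum total $\lambda$-value of a path from a source to $i$, counting both ends, or $\infty$ if there is no such path. By the claim, $\pi(i)\ge1$ for every sink. Draw $\theta$ uniformly from $(0,1)$, and remove each $i$ with

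$$\pi(i)-\lambda_i<\theta\le\pi(i).$$

Rectangle $i$ is removed with probability at most $\lambda_i$. In every long row, the first rectangle with $\pi(i)\ge\theta$ is removed. So Lemma 13 turns the remaining rectangles into a peelable bin. In expectation it provides at least $1-\lambda_i$ places for $i$.

*Combining the two.* Give total weight $c/(b+c)$ to the outcomes of the cut bin and $1/(b+c)$ to those of the shelf bin, in proportion to their probabilities. The places reserved for $i$ have total weight at least

$$\frac{c(1-\lambda_i)+E_i}{b+c}=1 .$$

The value is $(1+c)/(b+c)=55/38+O(\varepsilon)$. ∎

## A Proof of Lemma 6

In this appendix, $O(1)$ may depend on $\varepsilon$ and $\delta$. We first remove the small items.

*Few lengths.* The horizontal items have total height at most $1/\delta$. Sort them by nonincreasing width and slice the list into groups of total height $\varepsilon$, where the last group may be smaller. Replace each slice, in place, by a placeholder whose width is the minimum in its group. The placeholders of a group can hold the slices of the next group. We discard the first group, which has area at most $\varepsilon$. Treat the vertical items symmetrically. From now on, *pieces* are the large items and the placeholders.

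*Few coordinates.* We round the coordinates level by level, following [17]. Call the large and horizontal pieces *wide*. They have $O(1)$ different widths, all greater than $\delta$. The *level* of a piece is the largest number of wide pieces in a chain that ends with it, with chains as in Section 3.1. Levels are less than $1/\delta$, and slices inherit their level.

In round $r=1,\dots,\lfloor1/\delta\rfloor$, let $X_r$ consist of $0$, $1$ and the right sides of the wide pieces of level less than $r$. For consecutive points $s<s'$ of $X_r$, let $\Delta=\varepsilon\delta(s'-s)$ and do the following.

- Among the vertical pieces of level less than $r$, discard the parts in $(s,s+\Delta)$. Shift the parts in $(s+\Delta,s')$ to the left by $\Delta$.
- Shift each wide piece of level $r$ whose left side lies in $[s,s')$ to the left, until that side lies in $s+\Delta\mathbb Z$.

To see that the packing stays feasible, let $(i,j)$ be a chain in which $j$ moves, and let the left side of $j$ lie in $[s,s')$. Then $i$ has level less than $r$. The piece $j$ moves by at most $\Delta$ and does not pass $s$. If $i$ is wide, its right side lies in $X_r$ and is therefore at most $s$. If $i$ is vertical, its surviving parts to the right of $s$ move by $\Delta$. In both cases $i$ stays to the left of $j$.

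By induction $|X_r|=O(1)$, so the wide pieces end up with $O(1)$ different $x$-coordinates. Each round discards area at most $\varepsilon\delta$, for a total of at most $\varepsilon$.

Now repeat the procedure with the axes exchanged. This changes no $x$-coordinate, and it leaves the large and vertical pieces with $O(1)$ different $y$-coordinates. Altogether we have discarded area at most $4\varepsilon$.

*Few blocks.* These coordinates define a grid of size $O(1)$, in which each large item is a union of cells. A horizontal piece spans the full width of every cell that it meets, and a vertical piece spans the full height. Hence no cell meets both kinds.

Within one horizontal band of the grid, a horizontal line meets the horizontal pieces in one of $O(1)$ possible sets of intervals. Slice the horizontal pieces and reorder the slices within the band so that lines with equal sets become adjacent. The slices stay in cells that met horizontal pieces before, and they now form $O(1)$ horizontal blocks. Treat the vertical pieces symmetrically.

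The rest of the bin splits into $O(1)$ empty blocks. The total area of the pieces never increased, so these blocks have at least the area of the small items. ∎

## B Proof of Lemma 15

Consider the four *windows*

$$(0,\tfrac17),\qquad(\tfrac13,\tfrac9{20}),\qquad(\tfrac{11}{20},\tfrac23),\qquad(\tfrac67,1).$$

The two inner windows have length $7/60$. Let $v(I)$ be the sum, over the four windows, of the fraction of the window that $I$ covers. Define

$$\mu(I)=\frac{12|I|+v(I)}{16}.$$

This is a probability measure with density less than $2$, and it is symmetric about $1/2$. We repeatedly use $|I|>1/(k(I)+1)$.

**Part (a).** If $k(I)\ge2$, then $k(I)\mu(I)\ge\frac34\cdot\frac23=\frac12$. If $k(I)=1$, we may assume by symmetry that $I\supseteq(x,x+\frac12)$ with $x\le\frac14$. Then $I$ contains the second window. The first and third windows together contribute at least

$$(1-7x)^++\min\{1,\,7(x-\tfrac1{20})^+\}\ge\tfrac{13}{20}.$$

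Hence $16\mu(I)\ge6+1+\frac{13}{20}>\frac{15}2$.

**Part (b).** Let $f(I)=(k(I)-1)(12|I|+v(I))$ and $F=\sum_jf(I_j)$. Since $\sum_j\mu(I_j)=1$, the claim is equivalent to

$$F\ge(15r-9)/2 .$$

For an interval with $k=k(I)\ge2$ we have

$$f(I)\ge12\,\frac{k-1}{k+1}\qquad\text{and}\qquad f(I)\ge12-24|I|+v(I).\tag{1}$$

*Case 1: no interval is longer than $1/2$.* If $r\ge4$, then (1) gives $F\ge12r-20$, which suffices. If $r=3$, some interval has $k\ge3$. Then

$$F=16+16\sum_j(k(I_j)-2)\mu(I_j)\ge16+12\,\frac{k-2}{k+1}\ge19 .$$

*Case 2: one interval is longer than $1/2$, and $r\ge4$.* The other intervals cover a set $U=[0,t_1]\cup[1-t_2,1]$ with $t=t_1+t_2<\frac12$. By symmetry, let $t_1\ge t_2$. By (1),

$$F\ge12(r-1)-24t+v(U).$$

This suffices if $r\ge5$, or if $r=4$ and $t\le\frac7{16}$. In the remaining case, $U$ contains the first window. The second and fourth windows together contribute at least $\min\{1,7(t-\frac13)\}>\frac12$. So $F\ge24+\frac32$, as required.

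*Case 3: one interval is longer than $1/2$, and $r=3$.* The other two intervals $I$ and $J$ have total length less than $\frac12$. We must show $f(I)+f(J)\ge18$. An interval at either end of $[0,1]$ has $v(I)\ge\min\{1,7|I|\}$, which gives the following bounds.

| $k(I)$ | $2$ | $3$ | $4$ | $5$ | $\ge6$ |
|---|---|---|---|---|---|
| lower bound on $f(I)$ | $5$ | $8$ | $10$ | $12$ | $13$ |

Suppose first that both $I$ and $J$ are at an end, with $k(I)\le k(J)$. If $k(I)=2$ then $k(J)\ge6$, and if $k(I)\ge3$ then $k(J)\ge4$. The table gives the claim.

Otherwise, by symmetry, $I=[0,t]$ and $J=[t,t+s]$ with $t+s<\frac12$. Let $q=k(J)+1$, so that $s>1/q$.

- **$k(I)\ge6$.** If $k(J)\ge3$, then $f(J)\ge6$ by (1). If $k(J)=2$, then $v(J)\ge(1-7t)^++\min\{1,7t\}\ge1$, so $f(J)\ge5$.

- **$k(I)=5$.** Here $s<\frac13$, so $f(J)\ge6$ by (1).

- **$k(I)=4$.** Here $k(J)\ge3$, and we need $f(J)\ge8$. For $k(J)\ge5$ this follows from (1). For $k(J)=4$ we have $t+s>\frac25$, so $v(J)\ge\frac47$ and $f(J)\ge3(\frac{12}5+\frac47)>8$. For $k(J)=3$, the interval $J$ contains the second window, so $f(J)\ge2(3+1)=8$.

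- **$k(I)=3$.** Here $q\ge5$, and we need $f(J)\ge10$. For $q\ge12$ this follows from (1). For $5\le q\le12$, the interval $J$ covers $(\frac13,\frac14+\frac1q)$, so
$$f(J)\ge(q-2)\Big(\frac{12}q+\frac{60}7\Big(\frac1q-\frac1{12}\Big)\Big)=\frac{154-5q-288/q}{7}.$$
This is concave in $q$, and it is at least $10$ at $q=5$ and at $q=12$.

- **$k(I)=2$.** Here $q\ge7$. If $t+s\le\frac9{20}$, then $J$ lies in the second window, and $f(J)\ge\frac57(12+\frac{60}7)>13$. Otherwise $I\cup J$ covers the first two windows, and $J$ covers length $u=(\frac9{20}-t)^+$ of the second. Hence
$$f(I)+f(J)\ge12\Big(\frac9{20}-u\Big)+2-\frac{60u}7+(q-2)\Big(\frac{12}q+\frac{60u}7\Big)=\frac{97}5-\frac{24}q+\frac{(60q-264)u}{7}.$$
For $q\ge18$ this exceeds $18$. For $7\le q\le18$, we use $u>s-\frac1{20}>\frac1q-\frac1{20}$ and obtain the lower bound $(209-3q-432/q)/7$. This is concave in $q$, and it exceeds $18$ at $q=7$ and at $q=18$. ∎
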